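\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\avg}{\operatorname*{avg}}

\begin{document}

\title[Sharp multiplier theorems for the Hodge Laplacians]
{Sharp $p$-dependent spectral multiplier theorems for the Hodge Laplacians
on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

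\begin{abstract}
Let $\Delta_k$ be the Hodge Laplacian on $k$-forms on the Heisenberg group
$H_n$, of dimension $d=2n+1$. We prove that, for every $k$, the operator
$m(\Delta_k)$ is $L^p$-bounded if $m$ is a Mihlin--H\"ormander multiplier of
order $\tau>d\,|\frac1p-\frac12|$ and $p$ lies in the Stein--Tomas range
$|\frac1p-\frac12|\ge\frac1{d+1}$. The bound on $\tau$ cannot be lowered. We
also show that the larger range suggested by the Euclidean theory is false on
every $H_n$, and that on $H_1$ our range, $p\le\frac43$ or $p\ge4$, is the
exact one. The same results hold for the sub-Laplacian.
\end{abstract}

\subjclass[2020]{43A80, 42B15}
\maketitle

\section*{Introduction}

The Heisenberg group $H_n$, of dimension $d=2n+1$, carries a left-invariant and
$U(n)$-invariant Riemannian metric, and with it the Hodge Laplacians
$\Delta_k$, $0\le k\le d$. A function $m$ on the positive half-line is a
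\emph{Mihlin--H\"ormander multiplier of order} $\tau$ if
\[
\|m\|_{L^2_{\tau,\rm sloc}}=\sup_{r>0}\|m(r\cdot)\varphi\|_{L^2_\tau}<\infty
\]
for a non-trivial $\varphi\in C_c^\infty(0,\infty)$. M\"uller, Peloso and Ricci
proved that $m(\Delta_k)$ is then bounded on $L^p$ for $1<p<\infty$, provided
that $\tau>\frac d2$. They did so for $k\le1$ in \cite{MPR1} and for all $k$ in
\cite{MPR2}. For the sub-Laplacian $L$ this is the theorem of \cite{H,MS}. The
order $\frac d2$ is optimal if all $p$ are to be covered at once. This paper is
about the order needed for a single $p$.

Let $\cL$ be one of the $\Delta_k$ or $L$, and let $1<p<\infty$. Put
$\theta=|\frac1p-\frac12|$, and let $\tau(p)$ be the infimum of those
$\tau>\frac12$ for which every multiplier of order $\tau$ makes $m(\cL)$ bounded
on $L^p$. Interpolating the results above with $L^2$ gives
$\tau(p)\le\frac12+2n\theta$. For the Laplacian on $\R^d$ the conjectured value
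is $\max\{d\theta,\frac12\}$. This contains the Bochner--Riesz conjecture, a
proof of which for $d=3$ has been announced in \cite{O}. On compact manifolds
the value $d\theta$ is known in the Stein--Tomas range $\theta\ge\frac1{d+1}$
\cite{SS}. The proof rests on a restriction theorem, whose analogue for $L$ is
false \cite{M}. The first sharp result for $L$ is the recent theorem of
M\"uller, Niedorf, Seeger and Stovall \cite{MNSS}, according to which
$\tau(p)=d\theta$ for $\theta\ge\frac3{2(d+1)}$. They raise the problem of
enlarging this range. We know of no result of this kind for $\Delta_k$, even for
$k=0$.

Our main results are Theorems \ref{main} and \ref{lower}. For every $n$, $k$ and
$p$ they give
\[
\max\Big\{d\theta,\ \frac{1+(d+2)\theta}3\Big\}\le\tau(p)\le
\max\Big\{d\theta,\ \frac12+n\theta\Big\}.
\]
In particular, for all the $\Delta_k$ and for $L$,
\begin{enumerate}
\item $\tau(p)=d\theta$ in the whole Stein--Tomas range $\theta\ge\frac1{d+1}$;
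\item the Euclidean value $\max\{d\theta,\frac12\}$ is wrong for
$\frac1{2(d+2)}<\theta<\frac1{2(d-1)}$;
\item on $H_1$, $\tau(p)=3\theta$ if and only if $p\le\frac43$ or $p\ge4$.
\end{enumerate}
For comparison, the range of \cite{MNSS} on $H_1$ is $p\le\frac87$ or $p\ge8$.
For $n\ge2$ we do not decide whether $\tau(p)=d\theta$ when
$\frac1{4n}\le\theta<\frac1{2n+2}$, and for no $n$ do we determine $\tau(p)$
when $0<\theta<\frac1{4n}$. The lower bound $d\theta$ is of a familiar kind (see
\cite{MMN} for sub-Laplacians). The second lower bound is the new one. It is
reminiscent of the condition found in \cite{LR} for Hermite expansions. That
variable curvature can destroy Euclidean ranges is known from \cite{MiS,DGGZ}.

The decomposition of \cite{MPR1,MPR2} reduces the upper bound to the scalar
operators $\Delta_0-iaT$. We decompose these dyadically in the central frequency
(compare \cite{N}) and, as in \cite{MNSS}, estimate a square function for a
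propagator. As observed in \cite{MNSS}, one of the usual curvatures vanishes
here. In place of the $TT^*$ method used there, we adapt the broad--narrow
argument of Bourgain and Guth \cite{BG}, which turns out to tolerate one flat
direction. The multilinear estimate that it needs is of the type found in
\cite{BCT}, and we prove it by iterating the Loomis--Whitney inequality, as in
\cite{G,Be}. Two features of $H_n$ allow us to do this for long times and
uniformly over all scales. We localize frequencies by \emph{left} convolutions,
which commute exactly with the evolution, and we use the vertical drift of the
geodesics to control their returns to a given tube.

\section{The scalar operators}

Let $J=\left(\begin{smallmatrix}0&-I\\I&0\end{smallmatrix}\right)$ on $\R^{2n}$.
For $0<c\le1$, let $G_c$ be $\R^{2n}\times\R$ with the product
\[
(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac c2Jz\cdot z'\big).
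\]
Then $H_n=G_1$, and the other groups will arise by rescaling. On $H_n$ the fields
$X_j=\partial_{z_j}+\frac12(Jz)_j\partial_t$ and $T=\partial_t$ are orthonormal,
$L=-\sum X_j^2$, and $\Delta_0=L-T^2$. With $D=-i\nabla$, we consider on $G_c$
the left-invariant operator
\begin{equation}\label{A}
A=\big|D_z+\tfrac c2Jz\,D_t\big|^2+b^2D_t^2+acD_t,\qquad 0\le b\le3 .
\end{equation}
Here $a$ is a fixed real number, with $|a|<n$ except in Section 6. On $H_n$ we
have $A=L-b^2T^2-iaT$, and the joint spectrum of $(D_t,A)$ is the closure of the
union of the curves
\begin{equation}\label{fan}
\la\longmapsto\big(\la,\ (2j+n)|\la|+a\la+b^2\la^2\big),\qquad j\in\N .
\end{equation}

The right-invariant momentum $\om=(\zeta,\la)\in\R^{2n}\times\R$ is conserved
along the bicharacteristics of $A$. At the point $x=(z,t)$ it corresponds to the
left-invariant momentum $(\xi,\la)$, where $\xi=\zeta+c\la Jz$. The energy and
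the velocity are
\[
H(x,\om)=|\xi|^2+b^2\la^2,\qquad V(x,\om)=\big(2\xi,\ c\,\xi\cdot Jz+2b^2\la\big).
\]
Let $\gamma_s(x,\om)$ be the flow of $V(\cdot,\om)$. Since $V$ is linear in
$\om$, $\gamma_s(x,r\om)=\gamma_{rs}(x,\om)$. Moreover
$\gamma_s(x,\om)=x\,\gamma_s(0,(\xi,\la))$, and $\gamma_s(0,\om)=(z_s,t_s)$ with
\begin{equation}\label{flow}
z_s=\frac{2\sin u}{c\la}e^{uJ}\zeta,\qquad
t_s=\frac{2u-\sin2u}{2c\la^2}|\zeta|^2+2sb^2\la,\qquad u=c\la s .
\end{equation}

We need two forms of Mehler's formula, both of which can be checked by
differentiation. For $|u|<\frac\pi2$,
\begin{equation}\label{M1}
\begin{gathered}
e^{-isA}\big[e^{i(\zeta\cdot z+\la t)}\big]=(\cos u)^{-n}e^{-iau}e^{i\Phi},\\
\Phi=\la t+\frac{e^{uJ}\zeta\cdot z}{\cos u}
-\tan u\Big(\frac{|\zeta|^2}{c\la}+\frac{c\la|z|^2}4\Big)-sb^2\la^2 .
\end{gathered}
\end{equation}
For $c=1$, $\la>0$ and all $s$,
\begin{equation}\label{M2}
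\begin{gathered}
e^{-isA}\big[e^{i(\zeta\cdot z+\la t)-\la|z|^2/4}\big]
=e^{-i(n+a)u}e^{i\Psi-\la|z-z_s|^2/4},\\
\Psi=\la t+\cos u\ e^{uJ}\zeta\cdot z-\frac{\sin2u}{2\la}|\zeta|^2-sb^2\la^2 .
\end{gathered}
\end{equation}
Both $\partial_\la\Phi$ and $\partial_\la\Psi$ equal $t-t_s$ at $z=z_s$.

On $H_n$, for $b\in\{0,1\}$, let $\nabla_b=(X_1,\dots,X_{2n},bT)$. Let $|x|_b$ be
the associated control distance from the origin, and $\vol(r)$ the volume of a
ball of radius $r$. Thus $\vol(r)\approx r^{2n}\max\{r^2,br\}$.

\begin{lemma}\label{kernel}
Let $F$ be supported in $[\frac14,4]$, and let $\cK$ be the convolution kernel of
$F(A/N^2)$, $N>0$. Then, for $M\in\N$,
\[
\big\|(1+N|x|_b)^M\big(|\cK|+N^{-1}|\nabla_b\cK|\big)\big\|_2
\lesssim\vol(1/N)^{-\frac12}\|F\|_{C^{M+1}} .
\]
\end{lemma}

\begin{proof}
Since $|a|<n$, $A$ is a sum of terms $Y^*Y$, with $Y$ a complex combination of
the fields in $\nabla_b$, and $\|\nabla_bh\|_2\approx\|A^{1/2}h\|_2$. Hence
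$\cos(s\sqrt A)$ has finite propagation speed. Write
$F(r^2)=\sum_{i\ge0}F_i(r)$, with $F_i$ even,
$\supp\widehat F_i\subset[-2^i,2^i]$, and
$|F_i(r)|\lesssim2^{-i(M+1)}(1+|r|)^{-2d}\|F\|_{C^{M+1}}$. The kernel of
$F_i(\sqrt A/N)$ is supported where $N|x|_b\lesssim2^i$. By \eqref{fan}, the
Plancherel measure of $\{A\le r^2\}$ is $O(1/\vol(1/r))$. This bounds the $L^2$
norms of these kernels and of their gradients, and we sum over $i$.
\end{proof}

The passage from functions to forms rests on the following result, proved in
\cite{MPR1} for $k=1$ and in \cite{MPR2} in general.

\begin{theorem}[\cite{MPR1,MPR2}]\label{dec}
The space of $L^2$-$k$-forms is a finite orthogonal sum of $\Delta_k$-invariant
subspaces, with projections $\Pi_\nu$, and
\[
m(\Delta_k)=\sum_\nu U_\nu\,m(A_\nu)\,U_\nu^{-1}\Pi_\nu .
\]
Here the $U_\nu$ are unitary intertwining operators, and $U_\nu$ and
$U_\nu^{-1}\Pi_\nu$ are bounded in the $L^p$ norms, $1<p<\infty$. Each $A_\nu$
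acts componentwise. It is either $-T^2$ or $\phi(\Delta_0-iaT)$, where
$|a|\le n-1$ and
\[
\phi(s)=s+c_1\quad\text{or}\quad\phi(s)=s+c_1+c_2\pm\sqrt{s+c_2^2},
\qquad c_1\ge0,\ \ c_2\ge\tfrac12 .
\]
\end{theorem}

\section{Localization in the right-invariant frequency}

In Sections 2--4 we work on $G_c$, with estimates uniform in $b$ and $c$. Balls
$B(x,r)$ and the norm $|x|$ are Euclidean. We fix a large $C_0$ and a small
$\eps>0$ with $1/\eps\in\N$. For $\mu$ large we put
\[
P=A/\mu,\qquad\delta=\mu^{-\eps},\qquad K=\mu^{\eps^2},\qquad\Gamma=\mu^{\eps^3},
\]
and we let $S$ be a time with $\frac18\le S\le\mu^{C_0}$. In an exponent, $C$
depends only on $n$. Other constants may also depend on $a$, $\eps$ and $C_0$. A
quantity is \emph{negligible} if it is $O(\mu^{-M})$ for every $M$. We write
$X\lessapprox Y$ if $X\lesssim\Gamma^CY$ up to a negligible error.

Let $\delta^{-1}\mu^{-1/2}\le\beta\le\delta$, and put
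$\ell_\beta=\Gamma/(\beta\mu)$, so that $\ell_\beta\le\beta$. A
\emph{$\beta$-symbol} is a real function $\chi(\om)$, supported in a fixed bounded
subset of $\{|\la|\le3\}$, whose derivatives of order $j$ are $O(\beta^{-j})$. It
is a \emph{$\beta$-bump} with center $\om_0$ if it is supported in
$B(\om_0,C\beta)$. Every $\beta$-symbol is a sum of boundedly overlapping
$\beta$-bumps. We set
\[
\check\chi(x)=\Big(\frac\mu{2\pi}\Big)^d\int e^{i\mu\om\cdot x}\chi(\om)\,d\om,
\qquad\Op(\chi)v=\check\chi*v .
\]
For a bump, $|\check\chi(x)|\lesssim(\beta\mu)^d(1+\beta\mu|x|)^{-M}$. The
operator $\Op(\chi)$ is self-adjoint. Being a left convolution, it commutes with
$P$. We have
\begin{equation}\label{test}
\Op(\chi)v(x)=\langle v,\varphi_x\rangle,\qquad
\varphi_x(xw)=\check\chi(xwx^{-1})=(\chi^x)^\vee(w),
\end{equation}
where $\chi^x(\zeta+c\la Jz,\la)=\chi(\zeta,\la)$ for $x=(z,t)$.

\begin{lemma}\label{calc}
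Let the $\chi_j$ be $\beta$-symbols.
\begin{enumerate}
\item[(i)] If $\chi_1$ is constant near $\supp\chi_2$, then
$\Op(\chi_1)\Op(\chi_2)-\Op(\chi_1\chi_2)$ has negligible norm from $L^2$ to
$L^2\cap L^\infty$.
\item[(ii)] If there are $O(\mu^C)$ symbols and each support meets $O(1)$ of the
others, then $\|\sum\Op(\chi_j)v_j\|_2^2\lesssim\sum\|v_j\|_2^2$ and
$\sum\|\Op(\chi_j)v\|_2^2\lesssim\|v\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $x=(z,t)$, $y=(z',t')$ and $\kappa=\frac c2J(z-z')\cdot z'$,
\[
\check\chi_1*\check\chi_2(x)=\int\check\chi_1\big(x-y-(0,\kappa)\big)
\check\chi_2(y)\,dy .
\]
Expand in $\kappa$ to order $M$. The term of order $0$ is $(\chi_1\chi_2)^\vee$.
The term of order $j\ge1$ is a sum of Euclidean convolutions whose Fourier
transforms are products of $j$-th derivatives of $\chi_1$ and of $\chi_2$, so it
vanishes. Each factor $\kappa\partial_t$ contributes
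$\mu(\beta\mu)^{-2}\le\delta^2$, so the remainder is $O(\mu^C\delta^{2M})$ in
$L^1\cap L^\infty$. This proves (i).

For bumps, (ii) follows from (i) by expanding the square and by duality, since
$\|\check\chi_j\|_1\lesssim1$. Hence every $\Op(\chi)$ is bounded on $L^2$, and
the same argument gives the general case.
\end{proof}

In the next lemma only, the center $\om_0$ may be large, provided that its last
coordinate stays bounded.

\begin{lemma}\label{energy}
Let $\chi$ be a $\beta$-bump with center $\om_0$, and $|x|\lesssim1$. If the
spectrum of $v$ with respect to $P$ is at distance at least $\Lambda$ from
$\mu H(x,\om_0)$, then for every $M$
\[
|\Op(\chi)v(x)|\lesssim\mu^{d/2}\big(\beta\mu(1+|\om_0|)/\Lambda\big)^M\|v\|_2 .
\]
\end{lemma}

\begin{proof}
Under the Fourier transform in the variable $w$ of \eqref{test}, $P/\mu$ becomes
$|\zeta+\frac{ic\la}{2\mu}J\nabla_\zeta|^2+b^2\la^2+ac\la/\mu$. Since
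$1/(\beta\mu)\le\beta$, this operator minus $H(x,\om_0)$ maps $\chi^x$ to
$O(\beta(1+|\om_0|))$ times a (complex) bump with the same support. By iteration,
\[
\|(P-\mu H(x,\om_0))^M\varphi_x\|_2\lesssim\mu^{d/2}(\beta\mu(1+|\om_0|))^M,
\]
and the spectral theorem gives the conclusion.
\end{proof}

\begin{lemma}\label{prop}
Let $\chi$ be a $\beta$-bump with center $\om_0$, and $|x|\lesssim1$.
\begin{enumerate}
\item[(i)] If $|s|\le\frac14$, then $e^{-isP}\varphi_x$ has negligible $L^2$ norm
outside $B\big(\gamma_s(x,\om_0),C(\beta|s|+\ell_\beta)\big)$.
\item[(ii)] If $c=1$, $|\la|\ge\frac13$ on $\supp\chi$, and $|s|\le2S$, then
$e^{-isP}\varphi_x$ has negligible $L^2$ norm outside
\[
\bigcup_{|\om-\om_0|\lesssim\beta}
\Big(\gamma_s(x,\om)+\{(z,t):|z|\lesssim\beta,\ |t|\lesssim S\beta\}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{test} and left invariance we may take $x=0$.

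(i) By \eqref{M1}, $e^{-isP}\check\chi(w)$ is $(\mu/2\pi)^d$ times the integral in
$\om$ of $e^{i\mu\Phi}$ against a bump. We have
$\nabla_\zeta\Phi=(\cos u)^{-1}e^{-uJ}(z-z_s)$, and $\partial_\la\Phi=t-t_s$ at
$z=z_s$. Thus, for bounded $z$, $|\nabla_\om\Phi|\approx|w-\gamma_s(0,\om)|$. The
higher $\om$-derivatives of $\Phi$, and $\nabla_\om\gamma_s$, are $O(|s|)$.
Outside the ball in the statement, each integration by parts therefore gains a
factor $(\beta\mu|w-\gamma_s(0,\om_0)|)^{-1}\le\Gamma^{-1}$. For large $z$ we
integrate by parts in $\zeta$ alone, or in $\la$ alone if $|t|\gg|z|^2$.

(ii) An automorphism that changes the sign of $t$ (and of $a$) reduces us to
$\la>0$. With $\kappa=\mu\la|z|^2/4$, insert
$1=e^{-\kappa}\sum_{j<M}\kappa^j/j!+O(\kappa^M)$ in the integral that defines
$\check\chi$, and integrate by parts in $\zeta$. Up to an error
$O(\mu^C\delta^{2M})$ in $L^2$, we obtain
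\[
\check\chi(w)=\Big(\frac\mu{2\pi}\Big)^d\int
e^{i\mu\om\cdot w-\mu\la|z|^2/4}\chi_1(\om)\,d\om,\qquad
\chi_1=\sum_{j<M}\frac1{j!}\Big(\frac{-\la\Delta_\zeta}{4\mu}\Big)^j\chi,
\]
and $\chi_1$ is again a $\beta$-bump. Apply \eqref{M2} under the integral. Fix
$\zeta$, and split the $\la$-integral smoothly into intervals of length
$h=\mu^{-1/2}S^{-1}$. Let $\la_0$ be the center of one of them, and let
$(z^0,t^0)=\gamma_s(0,(\zeta,\la_0))$. We have
\[
\partial_\la\Psi=t-t_s+G\cdot(z-z_s),
\]
where $\partial_\la^jG=O(S^{j+1})$, and $\partial_\la^jz_s$ and
$\partial_\la^jt_s$ are $O(S^j)$ for $j\ge1$. So, once the factor
$e^{i\mu\la(t-t^0)}$ is removed, all derivatives of the integrand with respect to
$(\la-\la_0)/h$ are $O\big((1+\mu^{1/2}|z-z^0|)^{-M}\big)$. The integral over this
interval is therefore
\[
O\Big((1+\mu^{1/2}|z-z^0|)^{-M}(1+\mu^{1/2}S^{-1}|t-t^0|)^{-M}\Big).
\]
Since $\beta\mu^{1/2}\ge\delta^{-1}$, (ii) follows.
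\end{proof}

\section{Transport of energy along tubes}

In this section and the next, $g$ is a function with $\|g\|_\infty\le1$ and
$\|g\|_2\le\mu^{C_0}$, whose spectrum with respect to $P$ lies in
$[\mu/2,2\mu]$. We assume one of the following:
\begin{enumerate}
\item[(I)] $S=\frac18$, and $|D_t|\le2\mu$ on the spectrum of $g$;
\item[(II)] $c=1$, and $\mu/2\le|D_t|\le2\mu$ on the spectrum of $g$.
\end{enumerate}
Fix $W\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Our object is the square
function
\[
U(x)=\Big(\int|W(s/S)\,e^{-isP}g(x)|^2\,ds\Big)^{\frac12}.
\]
The negligible errors below come from operators of negligible norm applied to
$g$, and are $O(\mu^{-M}\|g\|_2^2)$.

Let $W_S(\rho)=(2\pi)^{-1/2}S\,\widehat W(S\rho)$ for $|\rho|\le\Gamma$, and
$W_S(\rho)=0$ otherwise. Put $g_\rho=W_S(P-\rho)g$, and define the density
\[
\nu_\chi(x)=\int|\Op(\chi)g_\rho(x)|^2\,d\rho .
\]
By Plancherel's theorem in $s$, up to a negligible error,
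\begin{equation}\label{time}
\nu_\chi(x)=\int|W(s/S)\Op(\chi)e^{-isP}g(x)|^2\,ds .
\end{equation}

Take a partition of unity on $\R^d$ at scale $\delta$. The pieces that miss the
$\la$-support of $g/\mu$-frequencies, that is, the range of $D_t/\mu$ in (I) or
(II), contribute nothing. By Lemma \ref{energy}, those whose center $\om_0$ has
$H(0,\om_0)\notin[\frac14,4]$ give a negligible total on $B(0,\delta)$. Hence, on
this ball and up to a negligible error,
\begin{equation}\label{start}
U^2\lesssim\delta^{-C}\sum_{\chi_*}\nu_{\chi_*},
\end{equation}
where the sum runs over $O(\delta^{-d})$ $\delta$-bumps. We fix one of them,
$\chi_*$, with center $\om_*$. For $\om$ near $\om_*$ and $x$ near $0$, the
quantities $|\om|$, $H$ and $|V|$ are comparable to $1$.

Write $\om=r\vartheta$, with $\vartheta$ in the hyperplane $\om_*+\om_*^\perp$. We
define a tree of \emph{caps} $\sigma$, those of generation $j$ having
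\emph{aperture} $\alpha_j=\delta K^{-j}$. The only cap of generation $0$ has symbol
$\chi_*$. The symbols of the children of a cap $\sigma$ of generation $j$ are the
non-zero products of $\chi_\sigma$ with the members of a partition of unity in
$\vartheta$ at scale $\alpha_{j+1}$. We use only apertures
$\beta\ge\delta^{-1}\mu^{-1/2}$, so there are at most $\eps^{-2}$ generations. A cap
$\sigma$ of aperture $\beta$ has $O(K^{d-1})$ children, and $\chi_\sigma$ is a
$\beta$-symbol supported where $|\vartheta-\vartheta_\sigma|\lesssim\beta$. A ball
of radius $\beta$ contains $O(1)$ of the centers $\vartheta_\sigma$ of this
generation. We write $\nu_\sigma=\nu_{\chi_\sigma}$, and let $\cT_\sigma(x;r,\ell)$
be the $\ell$-neighborhood of the arc
$\{\gamma_s(x,\vartheta_\sigma):|s|\le r\}$.

\begin{lemma}\label{trans}
Let $\sigma$ have aperture $\beta$, and let $|x|\lesssim\delta$.
\begin{enumerate}
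\item[(i)] $\nu_\sigma(x)\lessapprox\avg_{B(x,\ell_\beta)}\nu_\sigma$.
\item[(ii)] If $\ell_\beta\le\ell\le\beta\delta/\Gamma$, then
$\avg_{B(x,\ell)}\nu_\sigma\lessapprox
\avg_{\cT_\sigma(x;C\Gamma\ell/\beta,C\Gamma\ell)}\nu_\sigma$.
\item[(iii)] If $\ell=\ell_{\beta/K}$, then
$\int_{B(x,\ell)}\nu_\sigma\lessapprox\sum_{\sigma'}\int_{B(x,2\ell)}\nu_{\sigma'}$,
where $\sigma'$ runs over the children of $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to argue for each $\rho$ separately. The function
$v=\Op(\chi_\sigma)g_\rho$ has spectrum in $[\rho-\Gamma,\rho+\Gamma]$. Let
$\tilde\chi_\sigma$ be a slightly larger symbol, equal to $1$ near
$\supp\chi_\sigma$. By Lemma \ref{calc}, $v=\Op(\tilde\chi_\sigma)v$ up to a
negligible error. Split $\tilde\chi_\sigma$ into $\beta$-bumps $\chi_Q$ with centers
$r_Q\vartheta_\sigma$, $r_Q\approx1$. Since
$\partial_rH(x,r\vartheta_\sigma)\approx1$, Lemma \ref{energy} shows that all but
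$O(\Gamma)$ of the functions $\Op(\chi_Q)v$ are negligible on $B(x,\beta)$. For (i)
and (ii) it is thus enough to estimate one of them. The decay of $\check\chi_Q$ and
the Cauchy--Schwarz inequality give (i).

For (ii), put $r=\ell/\beta\le\delta/\Gamma$, and take $\Theta\in C_c^\infty$ equal
to $1$ on $[-1,1]$. Then $v=\Theta(r(P-\rho))v$, so
\[
\Op(\chi_Q)v=\frac1{2\pi r}\int\widehat\Theta(s/r)e^{-is\rho}
\Op(\chi_Q)e^{isP}v\,ds .
\]
The range $|s|>\Gamma r$ is negligible. Let $|s|\le\Gamma r$. By Lemma
\ref{prop}\,(i), when we evaluate $\Op(\chi_Q)e^{isP}v$ on $B(x,\ell)$ we may
restrict $v$ to the ball $B_s=B(\gamma_{r_Qs}(x,\vartheta_\sigma),C\Gamma\ell)$.
As $\Op(\chi_Q)e^{isP}$ is bounded on $L^2$,
\[
\int_{B(x,\ell)}|\Op(\chi_Q)v|^2\lessapprox\frac1r\int_{|s|\le\Gamma r}
\int_{B_s}|v|^2\,ds\lessapprox\frac\ell r
\int_{\cT_\sigma(x;C\Gamma r,C\Gamma\ell)}|v|^2 .
\]
This gives (ii).

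For (iii), write $v=\sum v_{\sigma'}$ with
$v_{\sigma'}=\Op(\chi_{\sigma'})g_\rho$. On $B(x,\ell)$, $v$ differs negligibly from
$\sum\Op(\tilde\chi_{\sigma'})(v_{\sigma'}1_{B(x,2\ell)})$, and Lemma
\ref{calc}\,(ii) applies.
\end{proof}

The next lemma is the only place where the boundedness of $g$ is used.

\begin{lemma}\label{tube}
If $\sigma$ has aperture $\beta$, $|x|\lesssim\delta$ and
$\cT=\cT_\sigma(x;C\delta,C\beta)$, then
$\int_\cT\nu_\sigma\lesssim S^2\beta^{d-1}$.
\end{lemma}

\begin{proof}
Let
\[
E=\bigcup_{|s|\lesssim S}\Big(\gamma_s(x,\vartheta_\sigma)
+\{(z,t):|z|\lesssim\beta,\ |t|\lesssim S\beta\}\Big).
\]
The curve has bounded speed, so $E$ is covered by $O(S/\beta)$ boxes of volume
$O(S\beta^d)$. Hence $|E|\lesssim S^2\beta^{d-1}$.

We claim that $\gamma_s(y,\om)\in E$ when $y\in\cT$, $|s|\le2S$ and $\om$ is within
$O(\beta)$ of $\supp\chi_\sigma$. In case (I) this is the Lipschitz dependence of
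the flow on its data. In case (II), use $u=\la s$ as parameter. By \eqref{flow}, for
fixed $|u|\lesssim S$ the point $\gamma_s(y,\om)$ depends only on $(y,\zeta/\la)$.
Its $z$-component has Lipschitz constant $O(1)$ in these variables, and its
$t$-component has Lipschitz constant $O(S)$. The claim follows.

After enlarging the constants in $E$, Lemma \ref{prop} allows us to replace $g$ by
$g1_E$ in \eqref{time}, for points of $\cT$. By Lemma \ref{energy} we may then also
discard the spectrum of $P$ outside $[\mu/8,8\mu]$. So we must estimate
$\int_{|s|\le2S}\int_\cT|e^{-isP}h|^2$, where
$h=1_{[\mu/8,8\mu]}(P)\Op(\chi_\sigma)(g1_E)$ satisfies $\|h\|_2^2\lesssim|E|$. In
case (I) unitarity suffices. In case (II) we show that
\begin{equation}\label{kato}
\int_\R\int_{-1}^1\int_{\R^{2n}}|e^{-isP}h(z,t)|^2\,dz\,dt\,ds\lesssim\|h\|_2^2 .
\end{equation}

Suppose, say, that $\la>0$ on $\supp\chi_\sigma$. By \eqref{fan},
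\[
e^{-isP}h(z,t)=\sum_j\int e^{i\la t-isP_j(\la)}h_j^\la(z)\,d\la,\qquad
P_j(\la)=\frac{(2j+n+a)\la+b^2\la^2}\mu,
\]
where the $h_j^\la$ are orthogonal for fixed $\la$, and vanish unless
$\la\approx P_j(\la)\approx\mu$. In this range $P_j'\approx1$ and
$P_{j+1}-P_j\approx1$. Hence the solutions $\la_j=\la_j(\rho)$ of $P_j(\la)=\rho$
satisfy $|\la_j-\la_{j'}|\gtrsim|j-j'|$. Use Plancherel's theorem in $s$, and then
the inequality $\int_{-1}^1|\sum a_je^{i\la_jt}|^2dt\lesssim\sum|a_j|^2$. The left
side of \eqref{kato} is then at most a constant times
\[
\int\sum_j\|h_j^{\la_j(\rho)}\|_2^2\,d\rho\approx\sum_j\int\|h_j^\la\|_2^2\,d\la
\approx\|h\|_2^2 .\qedhere
\]
\end{proof}

\section{The square function estimate}

Let $\sigma$ be a cap of aperture $\alpha\ge\delta^{-2}\mu^{-1/2}$. Its descendants
$1/\eps$ generations later have aperture $\beta=\alpha\delta$. We call them the
\emph{fine} descendants of $\sigma$. To such a cap $\sigma''$ we attach the bounded
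vector
\[
p(\sigma'')=\alpha^{-1}\pi V(0,\vartheta_{\sigma''})\in\R^{d-1},
\]
where $\pi$ is the orthogonal projection onto $V(0,\vartheta_\sigma)^\perp$. Fine
descendants $\sigma_0,\dots,\sigma_n$ are \emph{transversal} if each $p(\sigma_j)$,
$j\ge1$, is at distance at least $1/K$ from the affine span of the preceding ones.

\begin{lemma}\label{multi}
If $\sigma_0,\dots,\sigma_n$ are transversal, then, up to a negligible error,
\[
\int_{|x|\lesssim\delta}\prod_{j=0}^n
\Big(\avg_{B(x,4\ell_\beta)}\nu_{\sigma_j}\Big)^{\frac1n}dx
\lesssim\mu^{C\eps}\,\alpha^2\mu\,S^{\frac2n}\sum_{j=0}^n\int_{B(0,1)}\nu_{\sigma_j}.
\]
\end{lemma}

\begin{proof}
Write $x=\gamma_s(y,\vartheta_\sigma)$ with $y\in V(0,\vartheta_\sigma)^\perp$, and
use the coordinates $X=(s,y/\alpha)$. Their Jacobian is comparable to a constant.
The field $V(\cdot,\vartheta_\sigma)$ becomes $\partial_s$, and
$V(\cdot,\vartheta_{\sigma_j})-V(\cdot,\vartheta_\sigma)$ has $C^1$ norm $O(\alpha)$
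in the original coordinates. So, for $|x|\lesssim\delta$, the field
$V(\cdot,\vartheta_{\sigma_j})$ becomes $v_j+O(\delta)$, where
$v_j=(1,p(\sigma_j))$. By transversality, $|v_0\wedge\dots\wedge v_n|\ge K^{-n}$.

Put $r_0=4\ell_\beta/\alpha$, and note that $(\alpha^2\mu)^{-1}\le r_0\le\delta^2/\Gamma$.
For $r>r_0$, let $a_j(X,r)$ be the average of $\nu_{\sigma_j}$ over the ball of
radius $r$ about $X$ in the new coordinates. Let $a_j(X,r_0)$ be the average that
appears in the statement. Set
\[
I(r)=\int\prod_ja_j(X,r)^{1/n}\,dX .
\]
The domain of integration is $|x|\lesssim\delta$, and it is enlarged by $O(\delta)$
at each of the steps below.

Let $r_0\le r\le\delta^2/\Gamma$, $r_1=C\Gamma r$ and $r_2=r_1/\delta$. Apply Lemma
\ref{trans}\,(ii) with $\ell=\alpha r$, and, if $r>r_0$, average over the center of
the ball. We find that $a_j(X,r)\lessapprox$ the average of $\nu_{\sigma_j}$ over
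the straight tube centered at $X$, with direction $v_j$, length $r_2$ and radius
$r_1$. Indeed, over this length the trajectories deviate from straight lines by
$O(\delta r_2)$. Let $\pi_j$ be the orthogonal projection onto $v_j^\perp$. For $X$
in a ball $\cB$ of radius $r_2$ and center $X_0$, we obtain
\[
a_j(X,r)\lessapprox g_j(\pi_jX),\qquad
g_j(Y)=r_2^{-1}r_1^{-2n}\int_{C\cB\cap\pi_j^{-1}B(Y,r_1)}\nu_{\sigma_j}.
\]

Let $Z$ be the span of the $v_j$, so that $\dim Z^\perp=n$. For $Y\in Z^\perp$, let
$G_j(Y)$ be the integral of $g_j$ over $Y+(Z\cap v_j^\perp)$. With
$m_j=r_2^{2n}a_j(X_0,Cr_2)$, we have $\|G_j\|_1\lesssim m_j$ and
$\|G_j\|_\infty\lesssim r_1^{-n}m_j$. The Loomis--Whitney inequality in each
translate of $Z$, followed by H\"older's inequality, gives
\[
\int\prod_jg_j(\pi_jX)^{\frac1n}dX\lesssim K^C\int_{Z^\perp}\prod_jG_j^{\frac1n}
\lesssim\frac{K^C}{r_1}\prod_jm_j^{\frac1n}
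=K^C\frac{r_2^d}\delta\prod_ja_j(X_0,Cr_2)^{\frac1n}.
\]
Integrating in $X_0$, we conclude that
\[
I(r)\lessapprox K^C\delta^{-1}I(C\Gamma r/\delta).
\]

After at most $1/\eps$ such steps we reach a radius $r$ with
$\delta^2/\Gamma<r\lesssim\delta$. The factors $\delta^{-1}$ have product
$O(1/r_0)=O(\alpha^2\mu)$, and the other factors have product $O(\mu^{C\eps})$. The
ball of radius $r$ about $X$ is contained in $\cT_{\sigma_j}(x;C\delta,C\beta)$, and
its volume in the original coordinates is at least $\delta^C\beta^{d-1}$. By Lemma
\ref{tube}, $a_j(X,r)\lesssim\delta^{-C}S^2$. Therefore
$\prod_ja_j^{1/n}\le\sum_ja_j^{1+1/n}\lesssim\delta^{-C}S^{2/n}\sum_ja_j$, and we
integrate this inequality.
\end{proof}

\begin{proposition}\label{square}
Let $q=2+\frac2n$. Under the assumptions of Section 3,
\[
\int_{|x|\le\mu^{C_0}}U^q\lesssim\mu^{1+C\eps}S^{1+\frac2n}\|g\|_2^2 .
\]
\end{proposition}

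\begin{proof}
We omit negligible errors. Put $\mathcal M=\int_{B(0,2)}U^2$. By Lemma
\ref{calc}\,(ii) and the decay of $\check\chi_\sigma$, we have
$\sum_\sigma\int_{B(0,1)}\nu_\sigma\lesssim\mathcal M$, where the sum runs over any
one generation. Let $\mathcal E_j=\sum_\sigma\int_{|x|\le C_j\delta}\nu_\sigma^{q/2}$,
the sum running over generation $j$, with suitable increasing constants $C_j$. We
claim that, as long as $\alpha_j\ge\delta^{-2}\mu^{-1/2}$,
\begin{equation}\label{rec}
\mathcal E_j\lessapprox K^2\mathcal E_{j+1}
+\mu^{C\eps}\alpha_j^2\mu\,S^{\frac2n}\mathcal M .
\end{equation}

Fix $\sigma$ of aperture $\alpha=\alpha_j$. Cover the domain by boundedly overlapping
balls $\cB$ of radius $\ell_{\alpha/K}$, and consider one of them. For each child
$\sigma'$ put $c_{\sigma'}=\sup_{2\cB}\nu_{\sigma'}^{1/2}$. Call $\sigma'$
\emph{significant} if $c_{\sigma'}$ is at least $K^{-d}$ times the largest of these
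numbers. Among the fine descendants of $\sigma$ that descend from $\sigma'$, choose
$\sigma''$ with $\sup_{2\cB}\nu_{\sigma''}$ maximal. Since $\nu_\chi^{1/2}$ is
subadditive in $\chi$, we have
$c_{\sigma'}^2\lesssim\delta^{-C}\sup_{2\cB}\nu_{\sigma''}$.

Suppose first that the caps $\sigma''$ chosen for the significant children include a
transversal family $\sigma_0,\dots,\sigma_n$. As $q/2=(n+1)/n$, Lemma
\ref{trans}\,(i) gives, for $x\in\cB$,
\[
\nu_\sigma(x)^{\frac q2}\lesssim\delta^{-C}\prod_i\sup_{2\cB}\nu_{\sigma_i}^{\frac1n}
\lessapprox\delta^{-C}\prod_i
\Big(\avg_{B(x,4\ell_{\alpha\delta})}\nu_{\sigma_i}\Big)^{\frac1n}.
\]
Each $\sigma$ has $O(\delta^{-C})$ transversal families. By Lemma \ref{multi}, the
balls of this kind account for the last term in \eqref{rec}.

Otherwise, choosing the points one after another, we see that all these $p(\sigma'')$
lie within $1/K$ of an affine space $Y$ of dimension at most $n-1$. Put
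$\eta=(\vartheta_{\sigma''}-\vartheta_\sigma)/\alpha$. Then $V(0,\eta)$ lies within
$1/K$ of $Y+\R V(0,\vartheta_\sigma)$. Since $V(0,(\zeta,\la))=2(\zeta,b^2\la)$, a
comparison of the $\zeta$-components shows that $\eta$ lies within $O(1/K)$ of
\[
Y'+\R\vartheta_\sigma+\R(0,1),
\]
where $Y'$ is a fixed affine space of dimension at most $n-1$. The projection onto
$\om_*^\perp$ along $\vartheta_\sigma$ is bounded and fixes $\eta$. So $\eta$ lies
within $O(1/K)$ of a fixed affine space of dimension at most $n$. As
$|\eta|\lesssim1$, there are only $O(K^n)$ significant children.

The other children make a negligible relative contribution to $\sum c_{\sigma'}$ and
to $\sum c_{\sigma'}^2$, namely $O(1/K)$. We use the triangle inequality for the
supremum, Lemma \ref{trans}\,(iii) for the average, and then H\"older's inequality
over the significant children:
\[
\avg_\cB\nu_\sigma^{\frac q2}\le\sup_\cB\nu_\sigma^{\frac q2-1}\avg_\cB\nu_\sigma
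\lessapprox\Big(\sum c_{\sigma'}\Big)^{q-2}\sum c_{\sigma'}^2
\lesssim K^{n(q-2)}\sum c_{\sigma'}^q .
\]
Now $n(q-2)=2$, and $c_{\sigma'}^q\lessapprox\avg_{3\cB}\nu_{\sigma'}^{q/2}$ by Lemma
\ref{trans}\,(i). Summing over $\cB$ and $\sigma$, we obtain \eqref{rec}.

Let $j$ be the first index with $\beta=\alpha_j<\delta^{-2}\mu^{-1/2}$. For a cap
$\sigma$ of this generation, apply Lemma \ref{trans}\,(i) and (ii), with
$\ell=\ell_\beta$. This bounds $\nu_\sigma(x)$ by the average over a tube which is
contained in $\cT_\sigma(x;C\delta,C\beta)$ and has volume at least
$\delta^C\beta^{d-1}$. By Lemma \ref{tube}, $\nu_\sigma\lesssim\delta^{-C}S^2$, and so
$\mathcal E_j\lesssim\delta^{-C}S^{2/n}\mathcal M$.

We now iterate \eqref{rec}. Since $K^{2i}\alpha_i^2\le1$, $K^{2j}\le\mu$ and
$\Gamma^j\le\mu^\eps$, we get
$\mathcal E_0\lesssim\mu^{1+C\eps}S^{2/n}\mathcal M$. By \eqref{start},
\[
\int_{B(0,\delta)}U^q\lesssim\mu^{1+C\eps}S^{\frac2n}\int_{B(0,2)}U^2 .
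\]
The assumptions on $g$ are invariant under left translations. We apply this
inequality to $g(y\,\cdot)$, integrate over $|y|\lesssim\mu^{C_0}$, and use
$\int U^2\lesssim S\|g\|_2^2$.
\end{proof}

\section{$L^p$-boundedness of spectral multipliers of $\Delta_k$}

We return to $H_n$. In this section $A$ is either $L$ (with $b=0$) or $\Delta_0-iaT$,
$|a|<n$ (with $b=1$). Put
\[
\tau_0(\theta)=\max\{d\theta,\tfrac12+n\theta\}.
\]
The two expressions agree at $\theta=\frac1{d+1}$, that is, at the exponent
$q_0=2+\frac2n$.

\begin{proposition}\label{single}
Let $2\le q<\infty$, $\tau>\tau_0(\frac12-\frac1q)$ and
$\psi\in C_c^\infty(\frac12,2)$. If $R\ge2$ and $\supp\widehat F\subset[-R,R]$, then,
uniformly in $N>0$,
\[
\|(\psi F)(A/N^2)\|_{q\to q}\lesssim R^\tau\|F\|_2 .
\]
\end{proposition}

\begin{proof}
Let $\|F\|_2=1$. By Lemma \ref{kernel} we may take $R$ large. The norm on $L^2$ is
$O(R^{1/2})$. For every finite $q\ge2$ the norm on $L^q$ is $O(R^{d/2+\eps})$, by
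\cite[Theorem 6.4]{MPR1} or \cite{H,MS}. It suffices to prove that
\begin{equation}\label{restr}
\|(\psi F)(A/N^2)f\|_{q_0}\lesssim R^{\frac d{d+1}+C\eps}|E|^{1/q_0}
\qquad\text{if }|f|\le1_E .
\end{equation}
Indeed, real interpolation with a large exponent then gives the result for $q>q_0$,
and interpolation of this with $L^2$ gives it for $q\le q_0$.

If $bN>8R$, put $\mu=8R$ and dilate both $z$ and $t$ by $c=\mu/N$. Then $A/N^2$
becomes $P/\mu$ on $G_c$, with $b=1$, and $|D_t|\le2\mu$ on the relevant spectrum. We
are in case (I).

If $bN\le8R$, write
\[
1=\eta_0(8RD_t/N^2)+\sum_\mu\eta(\mu D_t/N^2),\qquad\mu=4R,\ 2R,\ R,\dots,
\]
with $\eta_0$ supported in $[-2,2]$ and $\eta$ in $\{\frac12\le|\la|\le2\}$. To the
first term we attach $\mu=8R$. By \eqref{fan}, the term with index $\mu$ annihilates
$\psi(A/N^2)$ unless $\mu\gtrsim1$ and $bN\le3\mu$. So there are $O(\log R)$ terms. For
each of them, apply the automorphic dilation by $\mu/N$. Then $A/N^2$ becomes $P/\mu$
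on $G_1$, with $b$ replaced by $bN/\mu\le3$, and the cutoff becomes $\eta_0(D_t/\mu)$
or $\eta(D_t/\mu)$. We are in case (I) or (II), respectively. In all cases $S=R/\mu$.

Thus we must estimate an operator $F(P/\mu)\Pi$, where $\Pi$ is $\psi(P/\mu)$ times
the cutoff in $D_t$, if there is one. By Lemma \ref{kernel}, $\Pi$ is uniformly
bounded on $L^\infty$.

Suppose that $\mu\le R^\eps$. Only $O(\mu)$ of the curves \eqref{fan} meet the spectral
support. The projection onto one of them, smoothly cut off to $|\la|\approx\mu$, is a
smooth compactly supported function of $(L,D_t)$. Its norm on $L^{q_0}$ is $O(\mu^C)$
by \cite{MRS} (see \cite[Theorem 6.2]{MPR1}). On this curve our operator is a
multiplier $F_j(D_t)$, whose kernel has $L^1$ norm
$\lesssim(\|F_j\|_2\|F_j'\|_2)^{1/2}\lesssim\mu^CR^{1/2}$. This is better than
\eqref{restr}.

Suppose now that $\mu>R^\eps$, and take $C_0$ to be a large multiple of $1/\eps$. By
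Lemma \ref{kernel}, the kernel of $F(P/\mu)\Pi$ has negligible $L^1$ norm outside the
set $\{|z|\le R^C,\ |t|\le R^{2C}\}$. Cover the group by boundedly overlapping left
translates of this set. In this way we may assume that $E$ lies in $B(0,R^C)$, and
estimate the output only on this ball (with a larger $C$). Then a constant multiple of
$g=\Pi f$ satisfies the assumptions of Section 3, and $\|g\|_2^2\lesssim|E|$. Moreover,
\[
|F(P/\mu)g|\le\int_{-R}^R|\widehat F(r)|\,|e^{irP/\mu}g|\,dr\lesssim\mu^{1/2}U .
\]
By Proposition \ref{square}, the $L^{q_0}$ norm of the left side is at most a constant
times
\[
\mu^{\frac{2n+1}{2n+2}+C\eps}\,S^{\frac{n+2}{2n+2}}\,|E|^{1/q_0}.
\]
Since $n+2\le2n+1$, $S\gtrsim1$ and $\mu S=R$, this proves \eqref{restr}.
\end{proof}

To sum over the dyadic scales we follow an argument of Seeger \cite{S}.

\begin{theorem}\label{scalar}
If $1<p<\infty$ and $\tau>\tau_0(|\frac1p-\frac12|)$, then
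$\|m(A)\|_{p\to p}\lesssim\|m\|_{L^2_{\tau,\rm sloc}}$.
\end{theorem}

\begin{proof}
By duality we may assume $p>2$. Normalize $m$, and fix $\tau'$ with
$\tau_0<\tau'<\tau$. Decompose $m$ dyadically, and then decompose the Fourier
transform of each rescaled piece dyadically. This gives
\[
m(A)=\sum_{R=2,4,\dots}\ \sum_{j\in\mathbb Z}(\psi F_{j,R})(A/N_j^2),\qquad N_j=2^{j/2},
\]
with $\supp\widehat F_{j,R}\subset[-R,R]$ and $\|F_{j,R}\|_2\lesssim R^{-\tau}$. Fix $R$,
call the summands $Q_j$, and put $\kappa=R^{\tau'-\tau}$. It suffices to show that every
finite sum $Q=\sum Q_j$ has norm $O(\kappa\log R)$ on $L^p$.

We have $\|Q_j\|_{p\to p}\lesssim\kappa$ by Proposition \ref{single}, and any sum of the
$Q_j$ has norm $O(\kappa)$ on $L^2$. Let $\mathrm M$ be the maximal operator for the
control distance, and $\mathrm M_2f=(\mathrm M|f|^2)^{1/2}$. Let $\cB$ be a ball of radius
$r$ for this distance, and $x\in\cB$. Lemma \ref{kernel} with $M=n+2$ and the
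Cauchy--Schwarz inequality give, on $\cB$,
\begin{align*}
\operatorname{osc}_\cB Q_jf&\lesssim\kappa R^CN_jr\,\mathrm M_2f(x)&&\text{if }N_jr\le1,\\
|Q_j(f1_{(2\cB)^c})|&\lesssim\kappa R^C(N_jr)^{-1}\mathrm M_2f(x)&&\text{if }N_jr\ge1 .
\end{align*}
We use the first bound when $N_jr\le R^{-C}$. When $N_jr\ge R^C$ we use the second,
together with the $L^2$ bound for $f1_{2\cB}$. Only $O(\log R)$ indices remain. So the
sharp maximal function satisfies
\[
(Qf)^\sharp\lesssim\kappa\,\mathrm M_2f
+\log R\,\Big(\sum_j(\mathrm MQ_jf)^p\Big)^{1/p}.
\]
Take $\tilde\psi\in C_c^\infty(\frac14,4)$ equal to $1$ on $\supp\psi$. Then
\[
\sum_j\|Q_jf\|_p^p\lesssim\kappa^p\sum_j\|\tilde\psi(A/N_j^2)f\|_p^p
\lesssim\kappa^p\|f\|_p^p,
\]
by interpolation between $L^2$ and $L^\infty$. The Fefferman--Stein inequality concludes
the proof.
\end{proof}

\begin{theorem}\label{main}
Let $0\le k\le d$, $1<p<\infty$ and $\theta=|\frac1p-\frac12|$. If $m$ is a
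Mihlin--H\"ormander multiplier of order
\[
\tau>\max\{d\theta,\tfrac12+n\theta\},
\]
then $m(\Delta_k)$ is bounded on $k$-forms in $L^p$, and $m(L)$ is bounded on
$L^p(H_n)$. The norms are $O(\|m\|_{L^2_{\tau,\rm sloc}})$.
\end{theorem}

\begin{proof}
By Theorems \ref{dec} and \ref{scalar}, we only have to consider the operators
$m(A_\nu)$. Since $\tau>\frac12$, $m(-T^2)$ is bounded by the one-dimensional multiplier
theorem. For each $\phi$ in Theorem \ref{dec}, the function $\phi-\phi(0)$ is smooth and
increasing. Together with its derivatives, it behaves like $s$ at infinity, and like $s$
or $s^2$ at $0$. By \cite[Lemmas 6.9 and 6.10]{MPR1}, such changes of variable and
translations preserve the Mihlin--H\"ormander condition of any order $\tau>\frac12$. So
Theorem \ref{scalar} applies to $m\circ\phi$.
\end{proof}

\section{Lower bounds for the order of smoothness}

\begin{theorem}\label{lower}
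Let $\cL$ be one of the $\Delta_k$ or $L$, let $1<p<\infty$, and put
$\theta=|\frac1p-\frac12|$. If
\[
\frac12<\tau<\max\Big\{d\theta,\ \frac{1+(d+2)\theta}3\Big\},
\]
then there is $m\in L^2_\tau$, supported in $[\frac12,2]$, such that $m(\cL)$ is not
bounded on $L^p$.
\end{theorem}

\begin{proof}
By duality we may assume $p<2$, and by Hodge duality $k\le n$. We first reduce the
computation to a scalar operator. If $\cL$ is $L$ or $\Delta_0$, put $\cD=I$ and $A=\cL$.
If $1\le k\le n$, we use the notation of \cite{MPR1}, so that
$B_j=(X_j-iX_{n+j})/\sqrt2$ and the $\beta_j$ are the dual $(1,0)$-forms. Put
\[
\cD f=\mathrm d\,\partial_b^*(f\,\beta_1\wedge\dots\wedge\beta_k),\qquad
A=\Delta_0-i(k+1)T,
\]
where $\mathrm d$ is the exterior derivative. By formulas (1.10) and (2.6) and
Proposition 2.2 of \cite{MPR1}, $\Delta_{k-1}$ acts as $\Delta_0-i(k-1)T$ on
$\partial_b^*$-closed $(k-1,0)$-forms. Also $L\bar B_j=\bar B_j(L-2iT)$. So in all cases
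$\cL\cD=\cD A$, and hence $e^{-is\cL}\cD=\cD e^{-isA}$ on Schwartz functions. The
positivity of $A$ will not be needed.

Fix a small $s_0>0$ and a non-zero $W\in C_c^\infty(s_0,2s_0)$. For $R$ large and
$|\rho-1|\le\frac14$, put $F_\rho(r)=\widehat W(R(r-\rho))$. We shall prove that, if
$\ell_0\le\ell\le R^{2/3}$, where $\ell_0$ is a large constant, then for some $\rho$
\begin{equation}\label{low}
\|F_\rho(\cL)\|_{p\to p}\gtrsim R^{d\theta-\frac12}\,\ell^{\frac12-2n\theta}.
\end{equation}

This implies the theorem. Indeed, let $\psi\in C_c^\infty(\frac12,2)$ equal $1$ on
$[\frac23,\frac32]$. By Theorem \ref{main}, $((1-\psi)F_\rho)(\cL)$ has norm $O(R^{-M})$
for every $M$. If the conclusion were false, the closed graph theorem would therefore give
$\|F_\rho(\cL)\|_{p\to p}\lesssim R^{\tau-1/2}$. The choices $\ell=\ell_0$ and
$\ell=R^{2/3}$ in \eqref{low} then yield $\tau\ge d\theta$ and
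$\tau\ge\frac13(1+(d+2)\theta)$.

To prove \eqref{low}, write $z=(z_1,z')$, and take
\[
f(z,t)=e^{iz_1}\,h\big(z_1/\ell,\,z'/\ell^{1/2}\big)\,h_0(t/R),
\]
with non-zero $h\in C_c^\infty(\R^{2n})$ and $\widehat h_0\in C_c^\infty(1,2)$. This
function is concentrated on a box of volume $v=\ell^{d/2}R$. Let $\tilde f$ denote any
finite sum of functions of this form with uniformly controlled profiles. The condition
$\ell\le R^{2/3}$ is exactly what gives
\[
X_1f=if+\ell^{-1}\tilde f,\qquad X_jf=\ell^{-1/2}\tilde f\quad(j>1),\qquad
Tf=R^{-1}\tilde f .
\]
Hence $(A-1)f=\ell^{-1}\tilde f$. Put $\Omega=\cD f$. Then $\|\Omega\|_p\lesssim v^{1/p}$
and $\|(\cL-1)\Omega\|_2\lesssim\ell^{-1}v^{1/2}$. Moreover
$\|\Omega\|_2\gtrsim v^{1/2}$. Indeed, for $k\ge1$ the coefficient of
$\beta_1\wedge\dots\wedge\beta_k$ in $\Omega$ is
$-\sum_{j\le k}B_j\bar B_jf=\frac12f+\ell^{-1/2}\tilde f$.

So half of the spectral measure of $\Omega$ lies within $O(1/\ell)$ of $1$. Averaging over
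$|\rho-1|\lesssim1/\ell$, we find a $\rho$ for which
\begin{equation}\label{L2}
\|F_\rho(\cL)\Omega\|_2^2\gtrsim\frac\ell R\,v .
\end{equation}

Next, take $\eta\in C_c^\infty(\frac12,3)$ equal to $1$ on $[1,2]$, and let $\cK$ be the
kernel of $F_\rho(A)\eta(RD_t)$. Then $F_\rho(\cL)\Omega=f*\cD\cK$. By Mehler's formula,
\[
\cK(Rz,R^2t)=R^{-n-1}\iint e^{iR(s\rho+\la t+\frac14|z|^2\la\cot(s\la))}
\,\mathfrak a(s,\la)\,ds\,d\la,
\]
where
\[
\mathfrak a(s,\la)=c_nW(s)\eta(\la)(\la/\sin s\la)^ne^{-is(a\la+b^2\la^2/R)}
\]
is bounded in $C_c^\infty$. Applying $\cD$ to $\cK$ multiplies the amplitude by smooth
factors whose $(s,\la)$-derivatives are $O((1+|z|)^2)$. Unless $|z|\approx s_0$,
integration by parts in $s$ shows that the integral is $O((R(1+|z|^2))^{-M})$. If
$|z|\approx s_0$, note that
\[
\la\cot(s\la)=\frac1s-\frac{s\la^2}3-\frac{s^3\la^4}{45}-\cdots
\]
has Hessian determinant $-\frac43s^{-2}+O(1)$ in $(s,\la)$. This does not vanish if $s_0$
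is small, so the integral is $O(R^{-1})$ by stationary phase. Thus
$\|\cD\cK\|_\infty\lesssim R^{-n-2}$, and
\[
\|F_\rho(\cL)\Omega\|_\infty\lesssim R^{-n-2}v .
\]

Combine this with \eqref{L2} and with the inequality
$\|G\|_2^2\le\|G\|_p^p\|G\|_\infty^{2-p}$. We obtain
\[
\|F_\rho(\cL)\|_{p\to p}^p\gtrsim\frac\ell R\big(R^{n+1}\ell^{-d/2}\big)^{2-p}.
\]
Since $\frac1p=\frac12+\theta$ and $\frac{2-p}p=2\theta$, this is \eqref{low}.
\end{proof}

Theorems \ref{main} and \ref{lower} give statements (1)--(3) of the Introduction, because
$\frac13(1+(d+2)\theta)>d\theta$ precisely when $\theta<\frac1{2(d-1)}$, and for $d=3$ this
number equals $\frac1{d+1}$. We end with the consequence for Bochner--Riesz means.

\begin{corollary}
Let $\cL$ be one of the $\Delta_k$ or $L$, and let $1<p<\infty$ and $\kappa>0$. The means
$(1-\cL/r)_+^\kappa$, $r>0$, are uniformly bounded on $L^p$ if
$\kappa>\max\{d\theta-\frac12,n\theta\}$. They are not uniformly bounded if
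\[
\kappa<\max\Big\{d\theta-\frac12,\ \frac{(d+2)\theta}3-\frac16\Big\}.
\]
In particular, they are not uniformly bounded on $L^3(H_1)$ when $\kappa<\frac19$.
\end{corollary}

\begin{proof}
The function $(1-s)_+^\kappa$ is a Mihlin--H\"ormander multiplier of every order less than
$\kappa+\frac12$, so the first statement follows from Theorem \ref{main}. For the second,
let $G=\psi F_\rho$, and let $G^{(\kappa+1)}$ be its Weyl derivative. For $s\ge0$,
\[
G(s)=c_\kappa\int_0^2G^{(\kappa+1)}(r)\,r^\kappa(1-s/r)_+^\kappa\,dr,
\qquad\int_0^2|G^{(\kappa+1)}|\lesssim R^\kappa .
\]
Uniform boundedness would thus give $\|F_\rho(\cL)\|_{p\to p}\lesssim R^\kappa$, which
contradicts \eqref{low}.
\end{proof}

\end{document}
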